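\documentclass[oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Critical points of positive harmonic functions]{Critical points of positive harmonic functions on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 3$, we construct a closed manifold of negative curvature on whose universal cover $M$ every positive harmonic function has infinitely many critical points. Hence $M$ has no system of bounded harmonic coordinates. This answers in the negative a question asked by H.~Wu in 1983, even under two-sided curvature bounds. A pointwise statement is also proved: at almost every boundary point where a harmonic function on $M$ is non-tangentially bounded from below, either its critical points accumulate non-tangentially or its gradient is integrable on every non-tangential tube.
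\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complete simply connected surface whose curvature is bounded above by a negative constant is conformally equivalent to the unit disc. It therefore carries two bounded harmonic functions which form a global system of coordinates. Much of the function theory of the disc survives in higher dimension. When $M$ is complete, simply connected and of pinched negative curvature, M.T.~Anderson \cite{And83} and D.~Sullivan \cite{Sul83} solved the Dirichlet problem on the sphere at infinity $\partial M$, and M.T.~Anderson and R.~Schoen \cite{AS85} represented positive harmonic functions by measures on $\partial M$. The Calder\'on--Stein theory of non-tangential limits was extended to these manifolds by F.~Mouton \cite{Mou95}, and to a class of Gromov hyperbolic manifolds by C.~Petit \cite{Pet13}.

In 1983, H.~Wu \cite[p.~139]{Wu83} asked whether the coordinates survive as well:

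{\it Let $M$ be a complete simply connected manifold of dimension $n$, with sectional curvature at most $-c<0$. Are there $n$ bounded harmonic functions giving global coordinates on $M$?}

The question is listed as open in \cite[Question 1.1]{ATU09}, and no answer seems to have been published. R.E.~Greene and H.~Wu \cite{GW75} had shown that harmonic functions, not necessarily bounded, embed any non-compact manifold of dimension $n$ in $\R^{2n+1}$. The examples of A.~Ancona \cite{Anc94} and A.~Borb\'ely \cite{Bor98} concern the Dirichlet problem, and their curvature is unbounded. The holomorphic analogue of the question was recently answered in the negative by a pinched K\"ahler threefold \cite{Ope26}, but this does not exclude harmonic coordinates.

Solutions of elliptic equations are known to degenerate more easily in dimension three than in the plane. A.D.~Melas \cite{Mel93} and R.S.~Laugesen \cite{Lau96} found homeomorphisms of the sphere with non-injective harmonic extension. Conductivities producing vanishing Jacobians or critical points are constructed in \cite{BMN04, Cap15, ABD17}. There the coefficients are adapted to given boundary values, or to a restricted family of them, and no sign is imposed on the curvature. For Wu's question, one negatively curved metric has to deal with all bounded functions at once.

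Our main result does this for all positive functions, and with a compact quotient.

\begin{theorem}\label{thm:main}
For every $n\geq 3$, there is a closed Riemannian manifold of dimension $n$ and negative sectional curvature on whose universal cover $M$ every positive harmonic function has infinitely many critical points.
\end{theorem}

A coordinate function has no critical point, and a bounded function becomes positive when a constant is added. After rescaling the metric, we obtain the following answer.

\begin{corollary}\label{cor:Wu}
For every $n\geq 3$, there is a complete simply connected manifold of dimension $n$, with sectional curvatures in an interval $[-b^2,-1]$, on which no harmonic function bounded on one side belongs to a global system of coordinates. Thus Wu's question has a positive answer in dimension two and a negative answer in every higher dimension.
\end{corollary}

We also locate the critical points near the boundary. Fix $o\in M$. For $\theta\in\partial M$ and $c>0$, the \textit{non-tangential tube} $\Gamma_c^\theta$ is the set of points at distance less than $c$ from the geodesic ray joining $o$ to $\theta$. A function is \textit{non-tangentially bounded from below at $\theta$} if it is bounded from below on each $\Gamma_c^\theta$. At almost every such point for the harmonic measure $\mu$, a harmonic function $u$ has finite energy $\int_{\Gamma_c^\theta}|\nabla u|^2$, by \cite{Pet13}. On our manifold, the absence of critical points improves the exponent.

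\begin{theorem}\label{thm:local}
The manifold $M$ of Theorem \ref{thm:main} can be chosen with the following additional property. Let $u$ be a harmonic function on $M$. For $\mu$-almost every $\theta$ at which $u$ is non-tangentially bounded from below, at least one of the following holds:
\begin{enumerate}
\item Some tube $\Gamma_c^\theta$ contains an unbounded set of critical points of $u$.
\item $\int_{\Gamma_c^\theta}|\nabla u|<+\infty$ for every $c>0$.
\end{enumerate}
\end{theorem}

The global part of the proof resembles \cite{Pet13} in its use of uniform estimates. There, Harnack inequalities give estimates with the same constants at every point, and these are applied to families of balls, and to unions of tubes, which Brownian motion cannot avoid. We place a periodic family of balls in hyperbolic space and change the metric inside them. The Harnack constant of the family does not depend on what is put in the balls. On the other hand, we can fill them so that a harmonic function escapes having a critical point in a ball only if its oscillation grows nearby by a prescribed, arbitrarily large factor. Comparing the two constants gives Theorem \ref{thm:main}. Theorem \ref{thm:local} follows from the same comparison inside a union of tubes, together with the geometric lemma of \cite{Pet13} and the finiteness of the Brownian energy.

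The filling is a long cone with a rounded tip. In the cone, a harmonic function of controlled growth is governed over a long range of scales by spherical harmonics of a single degree. If the degree is at least two, slow perturbations of the cross-section steer this harmonic to one with three or more nodal domains, which forces a critical point. If the degree is one, the critical point is produced in the tip by a diffeomorphism of the sphere, in the spirit of \cite{Mel93, Lau96}. Slowly varying cones were used under lower Ricci bounds by T.H.~Colding and A.~Naber \cite{CN13}. We also use a warping argument of the kind found in \cite{FJ89}, and a growth lemma of a type due to L.~Simon \cite{Sim85}.

The constant $b$ in Corollary \ref{cor:Wu} is not explicit. We do not know whether it can be taken close to $1$, nor whether $M$ has harmonic coordinates which are unbounded on both sides.

Section \ref{sect:prelim} collects the tools. The tip is built in section \ref{sect:tip}, and the cone in section \ref{sect:cones}. In section \ref{sect:Harnack} we define $M$ and compare growth with the Harnack inequality. Theorem \ref{thm:main} is proved in section \ref{sect:main}, and Theorem \ref{thm:local} in section \ref{sect:NT}.

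\section{Preliminaries}\label{sect:prelim}

Throughout, $n\geq 3$ and $(\Sigma,h)$ is the unit sphere of $\R^n$. We use freely the maximum principle, interior elliptic estimates and unique continuation \cite{Aro57}.

\subsection{Curvature of collars}

Consider a metric $g=dr^2+g_r$ on the product of an interval with $\Sigma$, and put $S=\frac12 g_r^{-1}\partial_rg_r$. Every tangent plane has an orthonormal basis $(\cos\alpha\,\partial_r+\sin\alpha\,e_1,\,e_2)$, with $e_1,e_2$ orthonormal and tangent to a slice. Its curvature is
$$K=K_{\rm rad}\cos^2\alpha+2K_{\rm mix}\cos\alpha\sin\alpha+K_{\rm tan}\sin^2\alpha,$$
where, by the equations of Riccati, Codazzi and Gauss,
\begin{equation}\label{eq:curv}
\begin{split}
K_{\rm rad}&=-\langle(\partial_rS+S^2)e_2,e_2\rangle,\\
K_{\rm mix}&=-\langle(\nabla_{e_1}S)e_2-(\nabla_{e_2}S)e_1,e_2\rangle,\\
K_{\rm tan}&=K_{g_r}(e_1,e_2)-\langle Se_1,e_1\rangle\langle Se_2,e_2\rangle+\langle Se_1,e_2\rangle^2.
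\end{split}
\end{equation}
In particular, $dr^2+w(r)^2h$ has negative curvature where $w''>0$ and $w'>1$.

\begin{lemma}\label{lem:flare}
Let $g=dr^2+g_r$ be a metric on $[0,2]\times\Sigma$ such that $K<0$ and $S>0$ along $r=0$. Let $\phi$ be a smooth convex function on $[0,2]$ which vanishes to infinite order at $0$ and satisfies $\phi'>0$ on $(0,2]$. Then $dr^2+e^{2N\phi(r)}g_r$ has negative curvature for all large $N$.
\end{lemma}

\begin{proof}
Put $b=N\phi'$. In the new metric $S$ becomes $S+b$, while $K_{g_r}$ is multiplied by $e^{-2N\phi}$ and $K_{\rm mix}$ by $e^{-N\phi}$. Let $\sigma$ be the least eigenvalue of $S$. Since $b'\geq0$, the curvatures of corresponding planes satisfy
$$K_N\leq K+C(1-e^{-2N\phi})-2b\sigma-b^2,$$
with $C$ independent of $N$. Convexity gives $1-e^{-2N\phi}\leq 2N\phi\leq 2rb$. Choose $r_*>0$ such that $K<0$ and $\sigma\geq Cr$ for $r\leq r_*$. Then $K_N<0$ there, for every $N$. For $r\geq r_*$, $b$ tends uniformly to $+\infty$ with $N$, so $K_N$ tends uniformly to $-\infty$.
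\end{proof}

\subsection{Harmonic functions on a cone}

Let $\cH_l$ be the space of spherical harmonics of degree $l$, with eigenvalue $m_l=l(l+n-2)$, and let $P_l$ be the orthogonal projection onto $\cH_l$. Fix $\beta>0$. On the cone $dr^2+\beta^2r^2h$, in a variable $s=\log r+\text{const}$, we have
$$r^2\Delta=L_0:=\partial_s^2+(n-2)\partial_s+\beta^{-2}\Delta_h .$$
Let $\lambda_l\geq0>\lambda_l^-$ be the roots of $\lambda(\lambda+n-2)=\beta^{-2}m_l$. A solution of $L_0u=0$ is a sum of terms $e^{\lambda_ls}\varphi_l$ and $e^{\lambda_l^-s}\varphi_l^-$, with $\varphi_l,\varphi_l^-\in\cH_l$. For any function $u$ and integer $j$, put
$$\cE_u(j)=\int_j^{j+1}\!\!\int_\Sigma\big(u_s^2+\beta^{-2}|\nabla_hu|^2\big),\qquad q_u(j)=\frac12\log\frac{\cE_u(j+1)}{\cE_u(j)}.$$
Since $\lambda_l\lambda_l^-+\beta^{-2}m_l=0$, there are no cross terms in the energy of a solution of $L_0u=0$:
\begin{equation}\label{eq:energy}
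\cE_u(j)=\sum_{\lambda}c_\lambda e^{2\lambda j},\qquad c_\lambda\geq0 .
\end{equation}
The sum runs over the non-zero exponents, and $c_\lambda=0$ only if the corresponding term of $u$ is absent. For each $l\geq1$, fix a number $\nu_l\in(\lambda_l,\lambda_{l+1})$.

\begin{lemma}\label{lem:three}
Let $l\geq1$. Let $L$ be a second order operator on $[j,j+3]\times\Sigma$, with smooth coefficients and no term of order zero. If its coefficients are close enough in $C^2$ to those of $L_0$, then every non-constant solution of $Lu=0$ with $q_u(j)\geq\nu_l$ satisfies $q_u(j+1)\geq\nu_l$.
\end{lemma}

\begin{proof}
Take $j=-1$. If the lemma fails, there are operators tending to $L_0$ and solutions of mean zero such that
$$\cE_u(0)=1,\qquad \cE_u(-1)\leq e^{-2\nu_l},\qquad \cE_u(1)\leq e^{2\nu_l}.$$
A subsequence converges in $C^1_{\rm loc}((-1,2)\times\Sigma)$ to a solution of $L_0u=0$ with the same three properties. By (\ref{eq:energy}), $\sum c_\lambda=1$ and $\sum c_\lambda\cosh 2(\lambda-\nu_l)\leq1$. This is impossible, because $\nu_l$ is not an exponent.
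\end{proof}

\subsection{Nodal domains and critical points}

Let $\cN_l$ be the set of $\varphi\in\cH_l$ for which $0$ is a regular value and $\{\varphi\neq0\}$ has at least three components. It is open in $\cH_l$ and stable under multiplication by non-zero scalars. For $l\geq2$ it is not empty: it contains the zonal harmonic, whose profile has $l$ simple zeros.

\begin{lemma}\label{lem:pass}
Let $\varphi\in\cN_l$ and $\lambda>0$. There is $\varepsilon>0$ with the following property. Let $Q$ be a compact connected manifold whose boundary $\{1\}\times\Sigma$ has a collar $[0,1]\times\Sigma$. Every smooth function $u$ on $Q$ such that $\|u-e^{\lambda s}\varphi\|_{C^1([0,1]\times\Sigma)}<\varepsilon$ has a critical point.
\end{lemma}

\begin{proof}
Attach $[1,\infty)\times\Sigma$ to $Q$, and give the result a complete metric equal to $ds^2+h$ for $s\geq0$. The gradient of $e^{\lambda s}\varphi$ is bounded away from zero for $s\geq0$. Suppose that $u$ has no critical point. For small $\varepsilon$, a cut-off on the collar gives a function $\tilde u$, equal to $u$ off $\{s\geq0\}$ and to $e^{\lambda s}\varphi$ for $s\geq1$, whose gradient is bounded away from zero everywhere. The flow of $\nabla\tilde u/|\nabla\tilde u|^2$ is complete. It identifies the manifold with $\tilde u^{-1}(0)\times\R$, and $\tilde u$ with the second projection. So $\{\tilde u>t\}$ and $\{\tilde u<-t\}$ are connected for every $t$. For large $t$, these sets lie in the cylinder and project onto $\{\varphi>0\}$ and $\{\varphi<0\}$. This contradicts $\varphi\in\cN_l$.
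\end{proof}

\subsection{Tubes and harmonic measure}

Let $M$ be complete, simply connected and of pinched negative curvature, with Green function $G$. The harmonic measure $\mu_x$ is the law of the limit in $\partial M$ of Brownian motion started at $x$, and $\mu=\mu_o$. For $E\subset\partial M$, write $\Gamma_c(E)=\bigcup_{\theta\in E}\Gamma_c^\theta$. The manifold $M$ satisfies the hypotheses of \cite{Pet13}. The following statements are Lemmas 5.1, 3.1, 5.6 and Corollary 1.2 of that paper; see also \cite{AS85, Mou95}.

\begin{proposition}\label{prop:Petit}
\begin{enumerate}
\item There are $\eta,c_0>0$ such that $\mu_x(E)\leq1-\eta$ whenever $E$ is a Borel set, $c>c_0$ and $x\notin\Gamma_c(E)$.
\item The harmonic function $x\mapsto\mu_x(E)$ has non-tangential limit $\mathbf 1_E(\theta)$ at $\mu$-almost every $\theta$.
\item For each $c>0$ there is $C$ such that $G(o,x)\frac{d\mu_x}{d\mu_o}(\theta)\geq 1/C$ for all $x\in\Gamma_c^\theta$.
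\item A harmonic function converges non-tangentially at $\mu$-almost every point where it is non-tangentially bounded from below.
\end{enumerate}
\end{proposition}

Integrating (3) in $\theta$ gives
\begin{equation}\label{eq:shadow}
\mu\{\theta \,|\, x\in\Gamma_c^\theta\}\leq C\,G(o,x).
\end{equation}

\section{Harmonic functions of lowest growth}\label{sect:tip}

In this section we build the tip. The next lemma is where the assumption $n\geq3$ is essential.

\begin{lemma}\label{lem:twist}
There are a closed geodesic ball $D$ of constant negative curvature, with $\partial D=\Sigma$, and a diffeomorphism $\Psi$ of $\Sigma$ isotopic to the identity, with the following property. For every non-zero $v\in\R^n$, the harmonic extension $U_v$ of $v\cdot\Psi$ to $D$ has a non-degenerate critical point in the interior of $D$.
\end{lemma}

\begin{proof}
Call a map $U$ from an open set to $\R^n$ \textit{folded} if $v\cdot U$ has a non-degenerate critical point for every unit vector $v$. By the implicit function theorem and the compactness of the unit sphere, this condition is open in $C^2_{\rm loc}$.

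Choose $n$ disjoint closed balls in the open Euclidean unit ball, with centres $x_1,\dots,x_n$, and a non-degenerate harmonic quadratic form $Q$. Let $(e_i)$ be the standard basis of $\R^n$. The map equal to $Q(x-x_i)e_i$ near the $i$-th ball is harmonic and folded. By Walsh's theorem \cite[\S2.6]{AG01}, a function harmonic near a compact set with connected complement is a uniform limit on that set of harmonic polynomials. So there is a harmonic polynomial map $U$ which is folded on the open unit ball. We scale it so that $|U|\leq1$ on $\Sigma$.

We claim that $U|_\Sigma$ is a weak-$*$ limit in $L^\infty$ of diffeomorphisms of $\Sigma$ isotopic to the identity. A vector of norm at most $1$ is the midpoint of two unit vectors. Cutting $\Sigma$ into small cells, and each cell into two parts of equal measure, we approximate $U|_\Sigma$ weakly by step functions with values in $\Sigma$. Given such a step function, choose finitely many disjoint closed discs, on each of which it is constant, covering all but a set of small measure. Since $\dim\Sigma\geq2$, an isotopy takes the centres to distinct points as close as we wish to the corresponding values. Precede it by an isotopy which shrinks each disc towards its centre. The resulting diffeomorphism is close to the step function in $L^1$, and the claim follows.

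Weak-$*$ convergence implies convergence of Poisson integrals in $C^2_{\rm loc}$. Hence some $\Psi$ has a folded Euclidean harmonic extension. The extension stays folded when the Euclidean metric is replaced by a nearby rotationally symmetric metric of constant negative curvature.
\end{proof}

\begin{proposition}\label{prop:tip}
There are $\beta\geq2$, $r_-\in(0,1)$ and a complete Riemannian manifold $X$, diffeomorphic to $\R^n$, such that:
\begin{enumerate}
\item Outside a ball, $X$ is $[r_-,\infty)\times\Sigma$ with a metric $dr^2+w_X(r)^2h$. Here $w_X=\beta r$ for $r\geq1$, while $w_X'>1$ and $w_X''>0$ on $[r_-,1)$.
\item The curvature is negative outside $\{r\geq1\}$.
\item Every non-constant harmonic function $u$ on $X$ with $\cE_u(j)=O(e^{2\nu_1j})$ as $j\to+\infty$ has a non-degenerate critical point.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1:} the metric. Take $D$ and $\Psi$ from Lemma \ref{lem:twist}, and attach $[0,\infty)\times\Sigma$ to $D$. Choose metrics $g_t$ on $\Sigma$ such that $dt^2+g_t$ continues the metric of $D$ for small $t$, and $g_t=\Psi^*h$ for $t\geq1$. Put $w=e^{N\phi}$ on $[0,2]$, with $\phi$ as in Lemma \ref{lem:flare}. Extend $w$ smoothly so that $w''>0$ on $(0,3)$ and $w''=0$ on $[3,\infty)$. We use the metric $dt^2+w(t)^2g_t$.

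For large $N$ we have $w'\geq2$ on $[1,\infty)$, and the curvature is negative for $t<3$. For $t\geq3$, $w=\beta(t-t_0)$ with $\beta\geq2$ and $t_0<3$. Identify the slices $t\geq1$ with $(\Sigma,h)$ through $\Psi$, and rescale the metric so that $r=(t-t_0)/(3-t_0)$ is arclength. This gives (1) and (2). In the next step we keep the unscaled metric.

\textbf{Step 2:} the functions of lowest growth. On the attached cylinder,
$$\Delta=\partial_t^2+\Big((n-1)\frac{w'}{w}+a\Big)\partial_t+w^{-2}\Delta_{g_t},$$
where $|a|\leq C_0$ independently of $N$, and $a=0$ for $t\geq1$. Let $R$ solve
$$(w^{n-1}R')'=(n-1)w^{n-3}R,\qquad R(1)=1,\quad R'(1)=0 .$$
It is increasing on $[1,\infty)$, so $R=c_1r^{\lambda_1}+o(1)$ at infinity, with $c_1>0$. For a unit vector $v$, define $\tilde u_v$ to be $U_v$ on $D$, $v\cdot\Psi$ for $0\leq t\leq1$, and $R(t)\,v\cdot\Psi$ for $t\geq1$. This function is continuous, is $C^1$ across $t=1$, and is harmonic in $D$ and for $t>1$. So, in the sense of distributions,
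$$|\Delta\tilde u_v|\leq C\big(\sigma_{\partial D}+w^{-2}\mathbf 1_{\{0<t<1\}}\big),$$
where $\sigma_{\partial D}$ is the surface measure and $C$ does not depend on $N$ or $v$.

With $t_1=\min\{t,1\}$, put
$$p(t)=w(t)^{1-n}e^{C_0t_1}\Big(1+\int_0^{t_1}w^{n-3}\Big),\qquad \zeta(t)=\int_t^\infty p,$$
and let $\zeta=\zeta(0)$ on $D$. We have $p(0)=1$. The quantity $p'+((n-1)w'/w+a)p$ is at least $w^{-2}$ on $(0,1)$ and vanishes for $t>1$. Therefore $-\Delta\zeta\geq\sigma_{\partial D}+w^{-2}\mathbf 1_{\{0<t<1\}}$. As $w\geq1$ is increasing, $p\leq2e^{C_0}w^{-2}$. As $w$ is convex,
$$\zeta(0)\leq 2e^{C_0}\Big(\int_0^2e^{-2N\phi}+\frac1{w(2)w'(2)}\Big),$$
which tends to $0$ as $N\to\infty$.

Solve the Dirichlet problem with data $\tilde u_v$ on larger and larger balls. By the maximum principle we obtain in the limit a harmonic function $u_v$ on $X$ with $|u_v-\tilde u_v|\leq C\zeta$. For large $N$, $u_v$ is close to $U_v$ on $D$, uniformly in $v$. Hence every $u_v$ has a non-degenerate critical point. Fix such an $N$.

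Let $u$ be as in (3). By (\ref{eq:energy}), it contains no term of exponent $\lambda_l$ with $l\geq2$. So $u=c+c'\tilde u_v+o(1)$ at infinity, for some constants $c,c'$ and some unit vector $v$. The maximum principle gives $u=c+c'u_v$, and $c'\neq0$ since $u$ is not constant.
\end{proof}

From now on $X$ and $\beta$ are fixed.

\section{Slowly varying cones}\label{sect:cones}

\subsection{A control lemma}

For $F\in C^\infty(\Sigma)$ and $l\geq1$, define
$$L_F=\beta^{-2}\big(-2F\Delta_h+(n-3)\nabla F\cdot\nabla\big),\qquad A_l(F)=-\frac{P_lL_F|_{\cH_l}}{\lambda_l-\lambda_l^-}.$$
For $\varphi,\varphi'\in\cH_l$, the vector field $\varphi'\nabla\varphi-\varphi\nabla\varphi'$ is divergence free. Integration by parts then gives
\begin{equation}\label{eq:mult}
\beta^2\int_\Sigma (L_F\varphi)\,\varphi'=\int_\Sigma\Big(2m_lF-\frac{n-3}2\Delta_hF\Big)\varphi\varphi' .
\end{equation}
In particular, $A_l(F)$ is a scalar when $F$ is constant.

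\begin{lemma}\label{lem:control}
Let $k\geq2$. There is $f_0\in C_c^\infty((0,1)\times\Sigma)$ such that, for $2\leq l\leq k$, every non-zero solution $y:[0,1]\to\cH_l$ of $\dot y=A_l(f_0(\tau,\cdot))\,y$ meets $\cN_l$.
\end{lemma}

\begin{proof}
Fix $l$, and let $\mathcal G$ be the group generated by the operators $\exp A_l(F)$. Let $\varphi\neq0$, and suppose that $\varphi'\in\cH_l$ is orthogonal to all the vectors $A_l(F)\varphi$. The operator $2m_l-\frac{n-3}2\Delta_h$ is a bijection of $C^\infty(\Sigma)$. So (\ref{eq:mult}) gives $\varphi\varphi'=0$, whence $\varphi'=0$ by analyticity. Thus some vectors $A_l(F_1)\varphi,\dots,A_l(F_d)\varphi$ form a basis of $\cH_l$, and the map
$$(t_1,\dots,t_d)\mapsto \exp A_l(t_1F_1)\cdots\exp A_l(t_dF_d)\,\varphi$$
is open at the origin. The orbits of $\mathcal G$ in the connected set $\cH_l\setminus\{0\}$ are therefore open, and $\mathcal G$ is transitive on it.

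By compactness of the unit sphere of $\cH_l$, there are $g_1,\dots,g_J\in\mathcal G$ such that every non-zero vector is sent into $\cN_l$ by some $g_j$. Put $g_0=\mathrm{Id}$, and write each $g_jg_{j-1}^{-1}$ as a product of operators $\exp A_l(F)$. Such an operator is the evolution produced by the function $\chi(\tau)F$, where $\chi$ is any bump function of integral one. Placing these functions on successive disjoint intervals, we get an evolution which passes through $g_1,\dots,g_J$. It remains to do this for $l=2,\dots,k$, one after the other.
\end{proof}

\subsection{The metrics}

Let $\cosh\rho_1=\beta$ and $r_0=\rho_1-\tanh\rho_1$. The line $\beta r$ is tangent to the graph of $\sinh(r+r_0)$ at the point $r=\tanh\rho_1$, which lies in $(\frac12,1)$. So we can fix a smooth function $W$ such that
$$W=\beta r\ \text{ for } r\leq\tfrac12,\qquad W''>0\ \text{ for } r>\tfrac12,\qquad W=\sinh(r+r_0)\ \text{ for } r\geq1 .$$
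We put $s=\log 2r$.

Let $k\geq2$, and take $f_0$ from Lemma \ref{lem:control}. Define $f\in C_c^\infty(\R\times\Sigma)$ by placing a translate of $f_0$ on each of the intervals $[-i-1,-i]$, $1\leq i\leq k$. Let $C_1=1+\sup|\partial_\tau f|$. Let $\delta$ be the inverse of a large integer, and put
$$s_0=-(k+2)/\delta,\qquad \rho=\tfrac12e^{s_0}.$$

Scale the metric of $X$ by $\rho^2$, keep the part inside the sphere $r=\rho$, and continue it by $dr^2+W^2h$ up to $r=2$. We obtain a smooth closed ball. For $r\geq\rho r_-$ its metric is $dr^2+w_0^2h$, where $w_0(r)=\rho\,w_X(r/\rho)$ for $r\leq\rho$ and $w_0=W$ for $r\geq\rho$. We call $\{s_0\leq s\leq0\}$ the \textit{neck}; there $w_0=\beta r$.

Fix a small $\varsigma>0$, independent of $\delta$, such that the region $s_0-2\varsigma\leq s\leq2\varsigma$ lies in $\{\rho r_-<r<1\}$ and satisfies $rw_0'>w_0/2$. Let $\chi(s)$ be a cut-off supported in this region, equal to $1$ on $[s_0-\varsigma,\varsigma]$, with derivatives bounded independently of $\delta$. Replace $dr^2+w_0^2h$ by
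\begin{equation}\label{eq:metric}
dr^2+w_0^2e^{2\psi}h,\qquad \psi=\delta f(\delta s,\cdot)+C_1\delta^2s\,\chi(s).
\end{equation}
Denote the resulting Riemannian ball by $B_{k,\delta}$. Near its boundary, it is isometric to the hyperbolic ball of radius $r_0+2$. For fixed $k$, the function $\psi$ and its derivatives on $\R\times\Sigma$ are $O(\delta)$.

\begin{lemma}\label{lem:negative}
For fixed $k$ and small $\delta$, the ball $B_{k,\delta}$ has negative curvature.
\end{lemma}

\begin{proof}
On the neck, $S=r^{-1}(1+\psi_s)\mathrm{Id}$, and
$$\psi_s=\delta^2(\partial_\tau f+C_1)\geq\delta^2,\qquad \psi_{ss}=O(\delta^3),\qquad \nabla_h\psi_s=O(\delta^2).$$
By (\ref{eq:curv}), for small $\delta$,
\begin{gather*}
r^2K_{\rm rad}=-(\psi_s+\psi_s^2+\psi_{ss})\leq-\delta^2/2,\qquad r^2K_{\rm mix}=O(\delta^2),\\
r^2K_{\rm tan}=\beta^{-2}-1+O(\delta)\leq-1/2 .
\end{gather*}
Thus $K_{\rm mix}^2<K_{\rm rad}K_{\rm tan}$, and the curvature is negative.

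On the rest of $\{\chi=1\}$, the metric is $dr^2+w^2h$ with $w=w_0\,(2r)^a$ and $a=C_1\delta^2$. There $w'>1$ for small $\delta$, and
$$r^2w''/w=r^2w_0''/w_0+a\,(2rw_0'/w_0-1+a)>0.$$
On the two regions where $\chi$ varies, the metric is, up to scale, an $O(\delta)$ perturbation of a fixed negatively curved metric on a compact set. Elsewhere it is unperturbed and has negative curvature.
\end{proof}

\subsection{Harmonic functions on the neck}

\begin{proposition}\label{prop:neck}
Let $k\geq2$. For all small $\delta$, every non-constant harmonic function $u$ on $B_{k,\delta}$ with $q_u(-3)<\nu_k$ has a critical point.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $u=u_\delta$ along a sequence $\delta\to0$. We pass to subsequences without changing notation. On the neck, $\psi=\delta F(\delta s)$, where $F(\tau)=f(\tau,\cdot)+C_1\tau$. Hence
\begin{equation}\label{eq:expansion}
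\begin{split}
r^2\Delta&=\partial_s^2+\big(n-2+(n-1)\psi_s\big)\partial_s+\beta^{-2}e^{-2\psi}\big(\Delta_h+(n-3)\nabla\psi\cdot\nabla\big)\\
&=L_0+\delta L_{F(\delta s)}+O(\delta^2),
\end{split}
\end{equation}
and the remainder has no term of order zero.

For small $\delta$, Lemma \ref{lem:three} applies throughout the neck to $\nu_1,\dots,\nu_k$. It follows that $q_u(j)<\nu_k$ for $s_0\leq j\leq-3$, and that
$$l(j):=\min\{l\geq1\,|\,q_u(j)<\nu_l\}$$
is non-decreasing in this range. It has at most $k-1$ jumps. So it is constant on the integers $j$ with $\delta j\in[-i-1,-i]$, for some $i\in\{1,\dots,k\}$. We may assume that $i$ and the constant value $l$ do not depend on $\delta$.

\textbf{Case 1:} $l=1$.

Then $q_u(j)<\nu_1$ for $s_0\leq j\leq s_0+1/\delta$. Normalize $u$ so that $\cE_u(s_0)=1$ and its mean on $[s_0,s_0+1]\times\Sigma$ is zero. Scaled by $\rho^{-2}$, the metrics converge to that of $X$ on compact sets. By the bound on $q_u$, interior estimates and the maximum principle, the functions $u_\delta$ converge in $C^2_{\rm loc}(X)$ to a non-constant harmonic function whose energy is $O(e^{2\nu_1j})$. By Proposition \ref{prop:tip}, the limit has a non-degenerate critical point. So $u_\delta$ has a critical point for small $\delta$, a contradiction.

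\textbf{Case 2:} $2\leq l\leq k$.

Write $\lambda=\lambda_l$ and $\lambda^-=\lambda_l^-$. Let $J\subset(-i-1,-i)$ be a compact interval outside which the corresponding copy of $f_0$ vanishes. Consider any integers $j_\delta$ at distance at most $1$ from $J/\delta$. We have $\nu_{l-1}\leq q_u<\nu_l$ on intervals centred at $j_\delta$ whose lengths tend to infinity. Divide $u(j_\delta+\cdot)$ by $\cE_u(j_\delta)^{1/2}$ and subtract a suitable constant. Along a subsequence, these functions converge in $C^2_{\rm loc}(\R\times\Sigma)$ to a non-constant solution of $L_0u=0$ with $\nu_{l-1}\leq q\leq\nu_l$ at all integers. By (\ref{eq:energy}), the limit is $c+e^{\lambda s}\varphi$, with $\varphi\in\cH_l\setminus\{0\}$.

Now define
$$y(s)=\frac{e^{-\lambda s}}{\lambda-\lambda^-}\,(\partial_s-\lambda^-)P_lu(s,\cdot)\in\cH_l .$$
For the function $c+e^{\lambda s}\varphi$, this expression equals $\varphi$. Since the sequence $j_\delta$ was arbitrary, we conclude that $y(s)\neq0$ for $\delta s\in J$ and small $\delta$. Moreover there are constants $c_s$ such that, uniformly for $\delta s\in J$,
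\begin{equation}\label{eq:onemode}
\big\|u(s+\sigma,\cdot)-c_s-e^{\lambda(s+\sigma)}y(s)\big\|_{C^2(\{|\sigma|\leq1\})}=o\big(e^{\lambda s}|y(s)|\big).
\end{equation}
Differentiating $y$ and using (\ref{eq:expansion}) and (\ref{eq:onemode}), we get
$$y'(s)=\frac{e^{-\lambda s}}{\lambda-\lambda^-}P_lL_0u=\delta A_l\big(F(\delta s)\big)y(s)+o\big(\delta|y(s)|\big).$$
Normalize $u$ so that $|y|=1$ at the left end of $J/\delta$. By Gronwall's lemma, $y(\tau/\delta)$ converges on $J$ to a non-zero solution $y_\infty$ of $\dot y=A_l(F(\tau))y$. The operators $A_l(F(\tau))$ and $A_l(f(\tau,\cdot))$ differ by a scalar. Lemma \ref{lem:control} therefore gives $\tau\in J$ with $y_\infty(\tau)\in\cN_l$.

By (\ref{eq:onemode}), after an affine change of its values, the function $u(\tau/\delta+\sigma,\cdot)$ converges to $e^{\lambda\sigma}y_\infty(\tau)$ in $C^1([0,1]\times\Sigma)$. We apply Lemma \ref{lem:pass} to the ball bounded by the sphere $s=\tau/\delta+1$. It gives a critical point of $u$ for small $\delta$, again a contradiction.
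\end{proof}

\section{Harnack inequality and growth}\label{sect:Harnack}

\subsection{The manifold}

Let $B\subset\Hy^n$ be a closed ball of radius $r_0+2$. Closed hyperbolic manifolds exist in every dimension \cite{Bor63}, and their fundamental groups are residually finite. So there is a torsion-free cocompact lattice $\Pi$ for which the translates of the concentric ball of radius $r_0+3$ are disjoint.

Replace each ball $\gamma B$, $\gamma\in\Pi$, equivariantly by a copy of $B_{k,\delta}$, which we still denote by $\gamma B$. The result is a simply connected manifold $M_{k,\delta}$, on which $\Pi$ acts freely, isometrically and cocompactly. For small $\delta$ its curvature is negative, hence pinched. The connected open set $\Omega=\Hy^n\setminus\Pi B$ is a subset of every $M_{k,\delta}$, always with the hyperbolic metric.

Fix a bounded connected open set $V\subset\Hy^n$ which contains $B$, whose translates cover $\Hy^n$, and with $\partial V\subset\Omega$. For instance, take a large open ball together with those open balls of radius $r_0+3$, concentric with some $\gamma B$, which meet it. Each $\gamma B$ is inside $V$ or disjoint from $\overline V$, so $V$ is defined in every $M_{k,\delta}$. Fix $o\in V\cap\Omega$, and put
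$$T=\{\sigma\in\Pi\,|\,\sigma V\cap V\neq\emptyset\},\qquad V^+=\bigcup_{\sigma\in T}\sigma V\supset\overline V .$$
The set $T$ is finite and symmetric, and generates $\Pi$. Let $d_T$ be the word metric and $|\gamma|=d_T(e,\gamma)$. The set $V^+\cap\Omega$ is connected.

\begin{lemma}\label{lem:Harnack}
There is $H\geq2$, independent of $k$ and $\delta$, such that every positive harmonic function $u$ on $\gamma V^+\subset M_{k,\delta}$ satisfies $\sup_{\gamma V}u\leq H\inf_{\gamma V}u$.
\end{lemma}

\begin{proof}
By the maximum principle, both extrema are attained on $\gamma\partial V$. The set $\partial V$ is compact in $V^+\cap\Omega$, which is connected and carries a fixed metric. The Harnack inequality of $V^+\cap\Omega$ gives the result.
\end{proof}

\subsection{The cost of avoiding a critical point}

We write $\osc_Au=\sup_Au-\inf_Au$.

\begin{proposition}\label{prop:doubling}
For every $\Lambda\geq1$, there are $k$ and $\delta$ such that $M_{k,\delta}$ has negative curvature and the following holds. Every harmonic function $u$ on $V^+$ with $\osc_{V^+}u\leq\Lambda\osc_Vu$ has a critical point in $B$.
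\end{proposition}

\begin{proof}
Let $Y$ be the connected manifold obtained by attaching to $V^+\cap\Omega$, in place of $B$, the punctured ball $\{0<r\leq2\}$ with metric $dr^2+W^2h$. It does not depend on $k$ or $\delta$. Let $\mathcal F$ be the family of harmonic functions on $Y$ with $|u|\leq\Lambda$ and $\osc_{\partial V}u=1$. It is compact in $C^1_{\rm loc}(Y)$. By unique continuation, $\cE_u(-3)$ and $\cE_u(-2)$ are positive for $u\in\mathcal F$. So $q_u(-3)$ is continuous and bounded on $\mathcal F$. Since $\nu_k\to\infty$, we can fix $k\geq2$ such that $q_u(-3)<\nu_k$ for all $u\in\mathcal F$.

Suppose that, for this $k$, there are counterexamples $u_\delta$ along a sequence $\delta\to0$. They are not constant, and we normalize them by $u_\delta(o)=0$ and $\osc_Vu_\delta=1$. Then $|u_\delta|\leq\Lambda$, and $\osc_{\partial V}u_\delta=1$ by the maximum principle. By (\ref{eq:metric}), the metrics converge to that of $Y$ on compact subsets of $Y$. So a subsequence of $(u_\delta)$ converges in $C^1_{\rm loc}(Y)$ to an element of $\mathcal F$, and $q_{u_\delta}(-3)<\nu_k$ for small $\delta$. This contradicts Proposition \ref{prop:neck}. Taking $\delta$ small also ensures negative curvature, by Lemma \ref{lem:negative}.
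\end{proof}

Neither $H$ nor $T$ depends on $k$ or $\delta$. We may therefore put
\begin{equation}\label{eq:kappa}
\kappa=\frac1{4\,|T|\,H^4},\qquad \Lambda=\frac3\kappa,
\end{equation}
and only then choose $k$ and $\delta$ by Proposition \ref{prop:doubling}. From now on, $M=M_{k,\delta}$. The closed manifold of Theorem \ref{thm:main} is $M/\Pi$. For a function $u$ on $M$, write $\omega_u(\gamma)=\osc_{\gamma V}u$.

\begin{corollary}\label{cor:decay}
Let $u$ be harmonic on $M$, $\gamma\in\Pi$ and $j\geq0$. If $u$ has no critical point in the balls $\gamma'B$ with $d_T(\gamma,\gamma')<j$, then
$$\omega_u(\gamma)\leq\kappa^j\max_{d_T(\gamma,\gamma')\leq j}\omega_u(\gamma').$$
\end{corollary}

\begin{proof}
Suppose that $\gamma B$ contains no critical point. Each set $\gamma\sigma V$ with $\sigma\in T$ meets $\gamma V$. So Proposition \ref{prop:doubling} gives
$$\Lambda\,\omega_u(\gamma)\leq\osc_{\gamma V^+}u\leq3\max_{\sigma\in T}\omega_u(\gamma\sigma).$$
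This is the case $j=1$, and the general case follows by induction.
\end{proof}

\section{Critical points of positive harmonic functions}\label{sect:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a positive harmonic function $u$ on $M$ has finitely many critical points. It is not constant. Subtracting a constant, we may assume that $\inf u=0$, and $u$ is still positive by the maximum principle. Applying Lemma \ref{lem:Harnack} along a chain of overlapping translates of $V$ gives
\begin{equation}\label{eq:chain}
H^{-|\gamma|-1}u(o)\leq u\leq H^{|\gamma|+1}u(o)\quad\text{on }\gamma V .
\end{equation}

Choose $j_0$ such that $\gamma B$ contains no critical point for $|\gamma|>j_0$. Corollary \ref{cor:decay} with $j=|\gamma|-j_0$, together with (\ref{eq:chain}) and (\ref{eq:kappa}), yields
$$\omega_u(\gamma)\leq\kappa^{|\gamma|-j_0}H^{2|\gamma|+1}u(o)\leq C\,H^{-2|\gamma|}$$
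for $|\gamma|>j_0$. After enlarging $C$, the last bound holds for all $\gamma$.

Take $\gamma_m\in\Pi$ with $\inf_{\gamma_mV}u\to0$. Then $|\gamma_m|\to\infty$. Fix $j$, and let $\gamma$ be the element of length $j$ on a shortest path from $e$ to $\gamma_m$. Adding the oscillations along the rest of the path, we obtain
$$H^{-j-1}u(o)\leq\inf_{\gamma V}u\leq\inf_{\gamma_mV}u+C\sum_{i\geq j}H^{-2i}.$$
Letting $m\to\infty$ gives $H^{-j-1}u(o)\leq2C\,H^{-2j}$ for every $j$. This contradicts $u(o)>0$.
\end{proof}

\section{Non-tangential behaviour of critical points}\label{sect:NT}

In this section, constants denoted by $C$ may depend on $M$ and on the functions considered. Put $g(\gamma)=\inf_{\gamma V}G(o,\cdot)$. Lemma \ref{lem:Harnack} applies to $G(o,\cdot)$ on all but finitely many of the sets $\gamma V^+$. Hence
\begin{equation}\label{eq:Green}
g(\gamma)\leq C\,H^{d_T(\gamma,\gamma')}g(\gamma')\qquad\text{for all }\gamma,\gamma'\in\Pi .
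\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $c>c_0$. For $N\in\mathbb N$, let $K$ be the closed ball of centre $o$ and radius $N$. Let $E$ be the set of $\theta$ such that $|u|\leq N$ on $\Gamma_c^\theta$ and $u$ has no critical point in $\Gamma_c^\theta\setminus K$. It is a closed set. By Proposition \ref{prop:Petit}(4), almost every $\theta$ at which $u$ is non-tangentially bounded from below and (1) fails belongs to $E$ for some $N$. It is thus enough to fix $N$ and $c'>0$, and to prove that $|\nabla u|$ is integrable on $\Gamma_{c'}^\theta$ for almost every $\theta\in E$.

Put $U=\Gamma_c(E)\setminus K$ and $v(x)=\mu_x(\partial M\setminus E)$. By Proposition \ref{prop:Petit}(1), $v\geq\eta$ outside $\Gamma_c(E)$. Define
$$\mathcal C=\{\gamma\in\Pi\,|\,\gamma V^+\cap K=\emptyset\text{ and }v\leq\eta/2\text{ on }\gamma V^+\},\qquad I(\gamma)=\int_{\gamma V}|\nabla u| .$$

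\textbf{Step 1:} we bound $I(\gamma)$ in terms of $v$.

Let $\gamma\in\mathcal C$, and let $j$ be the word distance from $\gamma$ to the set $Z=\{\gamma'\,|\,\gamma'V\not\subset U\}$. Since $\gamma V^+\subset U$, we have $j\geq2$. On $U$, the function $u$ is bounded by $N$ and has no critical point. Corollary \ref{cor:decay} gives $\omega_u(\gamma\sigma)\leq2N\kappa^{j-2}$ for every $\sigma\in T$. By interior estimates,
$$I(\gamma)\leq C\osc_{\gamma V^+}u\leq C\kappa^j .$$

Put $a(\gamma')=1$ if $\gamma'V$ meets $K$, and $a(\gamma')=\omega_v(\gamma')^2$ otherwise. Follow a shortest path from $\gamma$ to $Z$. Its last translate of $V$ meets $K$ or contains a point where $v\geq\eta$, while $v\leq\eta/2$ on the first one. So some $\gamma'$ on this path satisfies $a(\gamma')\geq\eta^2/(2j+2)^2$. Since $(j+1)^2\leq C2^j$ and $2\kappa<1$, it follows that
\begin{equation}\label{eq:Marc}
I(\gamma)\leq C\sum_{\gamma'\in\Pi}(2\kappa)^{d_T(\gamma,\gamma')}a(\gamma').
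\end{equation}

\textbf{Step 2:} we sum against the Green function.

We have $0\leq v\leq1$ and $\Delta v^2=2|\nabla v|^2$. Therefore $\int_MG(o,\cdot)|\nabla v|^2<+\infty$, which expresses the finiteness of the energy of $v$ along Brownian paths. Interior estimates give $\omega_v(\gamma')^2\leq C\int_{\gamma'V^+}|\nabla v|^2$. Together with (\ref{eq:Green}), this shows that $\sum g(\gamma')a(\gamma')<+\infty$. At most $|T|^i$ elements lie at distance $i$ from a given one, and $2\kappa H|T|<1$ by (\ref{eq:kappa}). Thus (\ref{eq:Green}) and (\ref{eq:Marc}) give
$$\sum_{\gamma\in\mathcal C}g(\gamma)I(\gamma)\leq C\sum_{\gamma'\in\Pi}g(\gamma')a(\gamma')\sum_{i\geq0}\big(2\kappa H|T|\big)^i<+\infty .$$

Let $\gamma\in\mathcal C$. By (\ref{eq:shadow}), used with a wider tube, and by Lemma \ref{lem:Harnack}, the set of $\theta$ for which $\Gamma_{c'}^\theta$ meets $\gamma V$ has measure at most $Cg(\gamma)$. Hence, for almost every $\theta$, the sum of $I(\gamma)$ over those $\gamma\in\mathcal C$ with $\gamma V\cap\Gamma_{c'}^\theta\neq\emptyset$ is finite.

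Finally, by Proposition \ref{prop:Petit}(2), $v$ tends non-tangentially to $0$ at almost every $\theta\in E$. For such a $\theta$, all but finitely many of the elements $\gamma$ with $\gamma V\cap\Gamma_{c'}^\theta\neq\emptyset$ belong to $\mathcal C$. So $|\nabla u|$ is integrable on $\Gamma_{c'}^\theta$ for almost every $\theta\in E$.
\end{proof}

\begin{thebibliography}{BMN04}

\bibitem[ABD17]{ABD17}
G.S. Alberti, G.~Bal, and M.~Di~Cristo.
\newblock Critical points for elliptic equations with prescribed boundary conditions.
\newblock {\em Arch. Ration. Mech. Anal.}, 226:117--141, 2017.

\bibitem[AG01]{AG01}
D.H. Armitage and S.J. Gardiner.
\newblock {\em Classical potential theory}.
\newblock Springer, London, 2001.

\bibitem[Anc94]{Anc94}
A.~Ancona.
\newblock Convexity at infinity and {B}rownian motion on manifolds with unbounded negative curvature.
\newblock {\em Rev. Mat. Iberoamericana}, 10(1):189--220, 1994.

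\bibitem[And83]{And83}
M.T. Anderson.
\newblock The {D}irichlet problem at infinity for manifolds of negative curvature.
\newblock {\em J. Differential Geom.}, 18(4):701--721, 1983.

\bibitem[Aro57]{Aro57}
N.~Aronszajn.
\newblock A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order.
\newblock {\em J. Math. Pures Appl. (9)}, 36:235--249, 1957.

\bibitem[AS85]{AS85}
M.T. Anderson and R.~Schoen.
\newblock Positive harmonic functions on complete manifolds of negative curvature.
\newblock {\em Ann. of Math. (2)}, 121(3):429--461, 1985.

\bibitem[ATU09]{ATU09}
M.~Arnaudon, A.~Thalmaier, and S.~Ulsamer.
\newblock Existence of non-trivial harmonic functions on {C}artan-{H}adamard manifolds of unbounded curvature.
\newblock {\em Math. Z.}, 263:369--409, 2009.

\bibitem[BMN04]{BMN04}
M.~Briane, G.W. Milton, and V.~Nesi.
\newblock Change of sign of the corrector's determinant for homogenization in three-dimensional conductivity.
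\newblock {\em Arch. Ration. Mech. Anal.}, 173:133--150, 2004.

\bibitem[Bor63]{Bor63}
A.~Borel.
\newblock Compact {C}lifford-{K}lein forms of symmetric spaces.
\newblock {\em Topology}, 2:111--122, 1963.

\bibitem[Bor98]{Bor98}
A.~Borb\'ely.
\newblock The nonsolvability of the {D}irichlet problem on negatively curved manifolds.
\newblock {\em Differential Geom. Appl.}, 8(3):217--237, 1998.

\bibitem[Cap15]{Cap15}
Y.~Capdeboscq.
\newblock On a counter-example to quantitative {J}acobian bounds.
\newblock {\em J. \'Ec. polytech. Math.}, 2:171--178, 2015.

\bibitem[CN13]{CN13}
T.H. Colding and A.~Naber.
\newblock Characterization of tangent cones of noncollapsed limits with lower {R}icci bounds and applications.
\newblock {\em Geom. Funct. Anal.}, 23:134--148, 2013.

\bibitem[FJ89]{FJ89}
F.T. Farrell and L.E. Jones.
\newblock Negatively curved manifolds with exotic smooth structures.
\newblock {\em J. Amer. Math. Soc.}, 2:899--908, 1989.

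\bibitem[GW75]{GW75}
R.E. Greene and H.~Wu.
\newblock Embedding of open {R}iemannian manifolds by harmonic functions.
\newblock {\em Ann. Inst. Fourier (Grenoble)}, 25:215--235, 1975.

\bibitem[Lau96]{Lau96}
R.S. Laugesen.
\newblock Injectivity can fail for higher-dimensional harmonic extensions.
\newblock {\em Complex Variables Theory Appl.}, 28:357--369, 1996.

\bibitem[Mel93]{Mel93}
A.D. Melas.
\newblock An example of a harmonic map between {E}uclidean balls.
\newblock {\em Proc. Amer. Math. Soc.}, 117:857--859, 1993.

\bibitem[Mou95]{Mou95}
F.~Mouton.
\newblock Comportement asymptotique des fonctions harmoniques en courbure n\'egative.
\newblock {\em Comment. Math. Helv.}, 70(3):475--505, 1995.

\bibitem[Ope26]{Ope26}
OpenAI.
\newblock A negatively pinched {K}\"ahler threefold without bounded holomorphic coordinates.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem[Pet13]{Pet13}
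C.~Petit.
\newblock Boundary behaviour of harmonic functions on hyperbolic manifolds.
\newblock arXiv:1302.5940, 2013.

\bibitem[Sim85]{Sim85}
L.~Simon.
\newblock Isolated singularities of extrema of geometric variational problems.
\newblock In {\em Harmonic mappings and minimal immersions}, volume 1161 of {\em Lecture Notes in Math.}, pages 206--277. Springer, Berlin, 1985.

\bibitem[Sul83]{Sul83}
D.~Sullivan.
\newblock The {D}irichlet problem at infinity for a negatively curved manifold.
\newblock {\em J. Differential Geom.}, 18(4):723--732, 1983.

\bibitem[Wu83]{Wu83}
H.~Wu.
\newblock Function theory on noncompact {K}\"ahler manifolds.
\newblock In {\em Complex differential geometry}, volume~3 of {\em DMV Sem.}, pages 67--155. Birkh\"auser, Basel, 1983.

\end{thebibliography}

\end{document}
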